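\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\Af}{\mathbb A}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
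\newcommand{\gp}{\mathfrak p}\newcommand{\gh}{\mathfrak h}
\newcommand{\Mbar}{\overline M}\newcommand{\Ybar}{\overline Y}
\newcommand{\ibar}{\overline\iota}\newcommand{\HH}{\mathsf H}
\newcommand{\mot}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\Bun}{\mathrm{Bun}_G}\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Igs}{\mathrm{Igs}}\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\spe}{\mathrm{sp}}

\title{The congruence relation in the case of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC(2020): 11G18, 14G35, 14C25, 14F42}

\begin{document}

\begin{abstract}
We prove the correspondence theoretic congruence relation for Shimura varieties of abelian type at every prime, for every level at that prime, and on every quasi-projective integral model: Frobenius is a root of the Hecke polynomial up to rational equivalence. For a datum of Hodge type which is quasi-split at $p$, and a model which is finite over the one of very special parahoric level, the relation is an identity of cycles, however deep the level. Examples show that rational equivalence cannot be dispensed with in general. The proof transports a Cayley--Hamilton identity for motivic sheaves on $\Bun$ through the Igusa stack to the Chow groups of the special fiber.
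\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(G,X)$ be a Shimura datum with reflex field $E$, put $d=\dim X$, and let $K\subset G(\Af^\infty)$ be a neat compact open subgroup. Then
$$G(\Q)\backslash(G(\Af^\infty)/K\times X)$$
is the set of complex points of a smooth quasi-projective $E$-variety $M={_K}M(G,X)$. Fix a prime $\gp|p$ of $E$ and suppose that $K=K^pK_p$. If $K_p$ is hyperspecial, Blasius and Rogawski \cite{BR} define a polynomial $H_\gp$ over the Hecke algebra $\cH(G(\Q_p)//K_p,\Q)$ and predict that it annihilates Frobenius on $\ell$-adic cohomology. The classical form of such a relation is an equation between correspondences in characteristic $p$.

\begin{conj}[Congruence relation for correspondences]\label{CR}
Let $K_p$ be hyperspecial and let $\Mbar$ be the special fiber of the smooth canonical model at $\gp$. Write $\Gamma$ for its Frobenius and $\ibar(A)$ for the specialization of the correspondence attached to a Hecke operator $A$. Then $\ibar(H_\gp)(\Gamma)=0$ in $\Q\otimes C_{rat}(\Mbar,\Mbar)$.
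\end{conj}

Here $C_{rat}$ is the group of \cite[definition A.1]{Bu}. It is the direct limit of the Chow groups $CH_d(\Sigma)$, where $\Sigma$ runs through the closed subsets of $\Mbar\times\Mbar$ which are proper over both factors.

The Siegel case is due to Faltings and Chai \cite{FC}, and many $PEL$ cases are treated in \cite{We,Mo,BW,Kos}. Our starting point is the theorem of B\"ultel \cite[theorem 4.7]{Bu}. It gives the conjecture for almost all $p$ if $(G,X)$ is of Hodge type, $G$ is an inner form of a split group, and the Hecke correspondences have no vertical components, a hypothesis called $(NVC)$. Later Li \cite{Li} dealt with spinor similitude groups, and Lee \cite{Lee} with data of Hodge type under a hypothesis on the unramified $\sigma$-conjugacy classes. All of these papers assume good reduction.

More is known on cohomology. Wu \cite{Wu}, following Xiao and Zhu \cite{XZ}, proved the prediction of Blasius and Rogawski for data of Hodge type, as an identity of cohomological correspondences. Koshikawa \cite{Ko} proved a relation for local Shimura varieties at any level, with coefficients given by the parameters of Fargues and Scholze \cite{FS}. By means of Igusa stacks, such relations were obtained for the cohomology of Shimura varieties with bad reduction in \cite{DHKZ1,vdH}, for data of abelian type in \cite{DHKZ2}, and for intersection cohomology in \cite{CHZ}. These $\ell$-adic results do not produce rational equivalences.

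The present paper proves the relation between correspondences with no assumption on the reduction. Let $W$ be the Weil group of $E_\gp$, and let $W^+$ consist of the elements inducing a non-negative power of the arithmetic Frobenius. For any $K_p$, an element $w\in W^+$ has a Hecke polynomial $H_w$ (definition \ref{poly}). It also defines a finite endomorphism $\Gamma_w$ of the geometric special fiber $\Mbar$ of any integral model (definition \ref{model}). Models may be singular, and may be defined over a ramified extension of $E_\gp$. We call a model \emph{complete} if its integral points are exactly the points of potentially good reduction. Cycles have coefficients in $\Lambda=\Q(\sqrt p)$.

\begin{thm}\label{intro}
Let $(G,X)$ be of abelian type. Let the prime $\gp$, the compact open subgroup $K_p$, the integral model $\cM$ and the element $w\in W^+$ be arbitrary, and consider the $d$-cycle $Z_w=\ibar(H_w)(\Gamma_w)$ on $\Mbar\times\Mbar$.
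\begin{itemize}
\item[(i)] $Z_w$ is rationally equivalent to zero.
\item[(ii)] If $\cM$ is proper or complete, then $Z_w=0$ in $\Lambda\otimes C_{rat}(\Mbar,\Mbar)$.
\item[(iii)] Suppose that $(G,X)$ is of Hodge type, that $G_{\Q_p}$ is quasi-split, that $K_p$ lies in a very special parahoric subgroup, and that $\cM$ is finite over the canonical integral model of that parahoric level. Then $Z_w=0$ as a cycle.
\end{itemize}
\end{thm}

The hypotheses of (iii) on $G_{\Q_p}$, $K_p$ and $\cM$ hold at almost all primes, so that B\"ultel's theorem is true without $(NVC)$ and without the assumption on inner forms. But the theorem also covers $p=2$, wildly ramified groups and arbitrarily deep level. We prove it more generally for linear combinations of elements of $W^+$.

The distinction between (ii) and (iii) is necessary. If $d>0$ and $w$ is a Frobenius element, then at every prime and level there are complete models on which the cycle $Z_w$ is not zero. For a Shimura curve at a prime dividing the discriminant, with $K_p$ maximal, it is non-zero on every complete normal model (subsection \ref{counter}).

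For data which are not of abelian type we obtain (i) and (ii) only conditionally, on the existence of an Igusa stack. We do not treat the boundary of a non-compact Shimura variety.

The proof has two parts.
\begin{itemize}
\item[(A)] The local part is a Cayley--Hamilton identity in the motivic homology of a space of modifications of $G$-bundles. The idea of deriving congruence relations in this way goes back to V.~Lafforgue \cite{La}, see also \cite{XZ,Ko}. We use Scholze's motivic version \cite{S2} of \cite{FS}. That this formalism should combine with Igusa stacks is anticipated in the introduction of \cite{DHKZ2}.
\item[(B)] The global part turns this identity into a rational equivalence on the special fiber, and keeps track of its support. We recover the Chow groups of a singular variety from the motive of its tube, and show that the equivalence can be supported on reductions of pairs of isogenous points. Statements (ii) and (iii) then come from the properness and the dimension of this support.
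\end{itemize}
Sections \ref{mot} and \ref{local} provide the tools and part (A). Part (B) is carried out in section \ref{global}, and section \ref{examples} contains (iii) and the counterexamples.

\section{Operations on Motives}\label{mot}

Put $k=\overline{\mathbb F}_p$, $C=\mathbb C_p$ and $S=\Spd C$. Chow groups and motives have coefficients in $\Lambda\subset\mathbb R$. All v-stacks live over $k$, and so do their unadorned products. As in \cite[section 2]{S2} we regard them as arc-stacks, by sending $\Spa(R,R^+)$ to the Berkovich spectrum of $R$.

\subsection{Berkovich motives}
Let $D(\cX)$ be the category of motivic sheaves on an arc-stack $\cX$. We use the following results of \cite{S1}. The last one goes back to Ayoub and to \cite{BGV}.
\begin{itemize}
\item[(M1)] The categories $D(\cX)$ carry a six functor formalism in which smooth maps without boundary are cohomologically smooth. The cohomology of a motivic sheaf satisfies arc-hyperdescent, is invariant under products with a closed disc, and is finitary, i.e.\ commutes with filtered colimits of strictly totally disconnected Banach rings. An open immersion $j$ with closed complement $i$ gives a triangle $j_!j^*\to\mathrm{id}\to i_*i^*$.
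\item[(M2)] $D(k)$ is Voevodsky's category $DM(k,\Lambda)$. The homological motive $\gh(V)$ of a smooth variety corresponds to that of its analytification.
\item[(M3)] $D(S)$ is compactly generated, and its compact objects are the dualizable ones. There is a symmetric monoidal, colimit preserving, $D(k)$-linear nearby cycles functor $\Psi:D(S)\to D(k)$.
\end{itemize}

Call a map $f:\cX\to\cB$ \emph{good} if $f^*$ has a left adjoint $f_\sharp$ after every base change, and these adjoints commute with base change. Good maps are stable under composition. For a good map we put
$$\mot{\cX/\cB}=f_\sharp\Lambda\in D(\cB).$$
This is covariant in $\cX$, and we write $\mot s$ for the morphism induced by a $\cB$-map $s$. Cohomologically smooth maps are good and satisfy the projection formula for $f_\sharp$. By a \emph{disc bundle} we mean a map which, arc-locally on the target, is the projection from a product with an open unit polydisc.

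\begin{lem}\label{good}
\begin{itemize}
\item[(i)] If $b:\cX'\to\cX$ is a disc bundle and $\cX'\to\cB$ is good, then $f:\cX\to\cB$ is good and $\mot b$ is an isomorphism.
\item[(ii)] If $\cX$ is a directed union of open subsheaves $\cX_\alpha$ which are good over $\cB$, then $\cX$ is good and $\mot{\cX/\cB}=\varinjlim\mot{\cX_\alpha/\cB}$.
\item[(iii)] Pull-back along a gerbe banded by a profinite group is fully faithful.
\end{itemize}
\end{lem}
\begin{proof}
For (ii), descent shows that $\varinjlim f_{\alpha\sharp}(-|_{\cX_\alpha})$ is the required adjoint. An open polydisc is an increasing union of closed ones, so in (i) the functor $b^*$ is fully faithful after any base change. Hence $(fb)_\sharp b^*$ is left adjoint to $f^*$. Assertion (iii) can be checked for a trivial gerbe over a strictly totally disconnected base. As motivic sheaves are finitary, it then says that a profinite group has no higher cohomology in a discrete $\Q$-vector space.
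\end{proof}

For $\cX$ good over $S$ we put
$$\HH_d(\cX)=\Hom_{D(k)}(\Lambda(d)[2d],\Psi\mot{\cX/S}).$$
Since $\Lambda(d)$ is compact, $\HH_d$ commutes with the unions in (ii).

Let $\Psi^R$ be the right adjoint of $\Psi$ and put $\cL=\Psi^R\Lambda$. We use the same letter for its pull-back to a stack over $S$. The unit $\Lambda\to\cL$ acquires a left inverse after applying $\Psi$. We call a morphism $B\to B'$ of motivic sheaves on a stack over $S$ \emph{negligible} if the composite $B\to B'\to B'\otimes\cL$ is zero. This property survives pull-back, and composition on either side.

\begin{lem}\label{negl}
Let $\cB$ be a v-stack and let $\alpha:B\to B'$ be a morphism in $D(\cB)\otimes_{D(k)}D(S)$ with $(1\otimes\Psi)\alpha=0$. Then the image of $\alpha$ in $D(\cB\times S)$ is negligible.
\end{lem}
\begin{proof}
By (M3), $\Psi^R$ preserves colimits and is $D(S)$-linear. So $1\otimes\Psi^R$ is right adjoint to $1\otimes\Psi$, with unit $B'\to B'\otimes\cL$. The composite of $\alpha$ with this unit is adjoint to $(1\otimes\Psi)\alpha$.
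\end{proof}

\subsection{Tubes}
For a perfectoid Tate ring $R$ put $\tilde R=R^\circ/R^{\circ\circ}$. This ring is unchanged by tilting. For a projective $k$-scheme $V$ let $V^\dagger$ be the arc-sheaf over $S$ associated with $R\mapsto V(\tilde R)$. Sheaves of this kind occur in the theory of specialization maps of Gleason and Heuer, see \cite{Gl}.

Every Banach $C$-algebra has an arc-cover by a Banach product $R$ of algebraically closed fields. For such $R$, each connected component of $\Spec R^\circ$ or of $\Spec\tilde R$ is the spectrum of a valuation ring with algebraically closed fraction field. Moreover, a point of a finitely presented scheme over a component spreads to an open and closed neighborhood.

Let $\cY$ be projective over the integers of a finite extension of $\breve\Q_p$ in $C$, with generic fiber $Y$ and special fiber $\Ybar$. The valuative criterion gives specialization maps
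$$Y_C^{an}\longrightarrow Y^\diamond\times S\stackrel{\spe}{\longrightarrow}\Ybar^\dagger,$$
and we denote the composite by $\spe$ too. Note that $\spe$ is defined on points with values in any untilt. In the same way one has $\spe:V_{C^\flat}^{an}\to V^\dagger$.

\begin{lem}\label{tube}
On the category of projective $k$-schemes the following holds.
\begin{itemize}
\item[(i)] $V\mapsto V^\dagger$ preserves finite limits and surjections, and takes closed immersions to open immersions.
\item[(ii)] If $V$ is smooth, then $V^{an}_{C^\flat}\to V^\dagger$ is a disc bundle. So is $(\PP^N_C)^{an}\to(\PP^N_k)^\dagger$.
\item[(iii)] For every morphism $V\to V'$ the map $V^\dagger\to V'^\dagger$ is good.
\item[(iv)] There are isomorphisms $\HH_d(V^\dagger)\cong CH_d(V)$, compatible with push-forward.
\end{itemize}
\end{lem}
\begin{proof}
Let $R$ be a product of fields as above. Finite limits are clearly preserved. A surjection of projective schemes is surjective on $\tilde R$-points, by the valuative criterion on each component and spreading out. After a finite partition of the spectrum, an $\tilde R$-point lies in an affine open subset. Lift the values of the equations of a closed subscheme to $f_1,\dots,f_n\in R^\circ$. The corresponding subsheaf then pulls back to the open set $\{|f_1|,\dots,|f_n|<1\}$. This proves (i).

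Part (ii) is the usual fibration lemma for tubes. We may assume that the affine open subset has \'etale coordinates. For every perfectoid $R$-algebra $R'$ the pair $(R'^\circ,R'^{\circ\circ})$ and its tilt are henselian. So lifts of the given point correspond to lifts of its coordinates, and these form an open polydisc.

For (iii) embed $V$ into $V'\times\PP^N$. The inverse image of $V^\dagger$ in $V'^\dagger\times_S(\PP^N_C)^{an}$ is open by (i), hence good over $V'^\dagger$. It is a disc bundle over $V^\dagger$ by (ii), so lemma \ref{good} applies.

By (ii) and (M2) we have $\Psi\mot{V^\dagger/S}\cong\gh(V)$, functorially in smooth $V$. Both sides take proper hypercoverings to colimit diagrams. For the left side this follows from (i) and (M1), and for the right side it is $h$-descent for rational motives \cite{CD}. By \cite{dJ}, every $V$ has a proper hypercovering by smooth projective schemes, and any finite number of them can be refined compatibly with given morphisms. Hence the isomorphism extends functorially to all $V$. Finally $\Hom(\Lambda(d)[2d],\gh(V))=CH_d(V)$ for proper $V$, see \cite{Ke}.
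\end{proof}

\section{A Proposition on the Hecke Stack}\label{local}

This section is local. Let $\mu$ be the conjugacy class of Hodge cocharacters, so that $d=\langle2\rho,\mu\rangle$. Let $q$ be the order of the residue field of $E_\gp$. An element $w\in W$ acts on $k$ by $x\mapsto x^{q^{n(w)}}$, and $W^+=\{w\mid n(w)\geq0\}$.

\subsection{The Hecke polynomial at arbitrary level}
Let $r$ be the representation of $\hat G\rtimes W$ of highest weight $\mu$ in which $W$ fixes the highest weight vector, and put $m=\dim r$. For an $L$-parameter $\varphi$ we set
$$r_\varphi(w)=q^{n(w)d/2}\,r(\varphi(w)),$$
and extend this linearly to $\Lambda[W]$. Write $\varphi_\pi$ for the Fargues--Scholze parameter of an irreducible smooth representation $\pi$ of $G(\Q_p)$. It is normalized so that for tori it agrees with Deligne's convention for class field theory, in which uniformizers correspond to geometric Frobenius elements. By \cite[theorem 1.2]{S2}, an invariant regular function of $\varphi$ defined over $\Lambda$ gives an element of the Bernstein center over $\Lambda$, which acts on $\pi$ by its value at $\varphi_\pi$.

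\begin{defn}\label{poly}
The Hecke polynomial of $a\in\Lambda[W^+]$ is the polynomial $H_a(t)=\sum_{i=0}^mA_it^i$ over the Bernstein center which belongs to the function $\varphi\mapsto\det(t-r_\varphi(a))$.
\end{defn}

We let $A_i$ act on the representation $\Lambda[G(\Q_p)/K_p]$, and identify it with the image of the trivial coset. This is a $K_p$-invariant combination of cosets, that is, an element of $\cH(G(\Q_p)//K_p,\Lambda)$. The parameters $\varphi_\pi$ are compatible with parabolic induction \cite{FS}, so for unramified $\pi$ they are the Satake parameters. Hence $H_w=H_\gp$ if $K_p$ is hyperspecial and $n(w)=1$, with the conventions of \cite[section 3]{Bu}.

We fix $a$ and expand
\begin{equation}\label{expand}
\sum_ia^i\otimes A_i=\sum_{\nu=1}^Nc_\nu\,w_\nu\otimes g_\nu K_p
\quad\text{in}\quad\Lambda[W^+]\otimes\Lambda[G(\Q_p)/K_p].
\end{equation}
Put $g_0=1$ and $K_p'=\bigcap_{\nu=0}^Ng_\nu K_pg_\nu^{-1}$.

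\subsection{The motivic Hecke operator}
Let $F/E_\gp$ be a finite Galois extension in $C$, let $\breve F$ be the completion of its maximal unramified extension, and let $\Delta$ be the quotient of $W$ by the inertia group of $F$. If $V$ is a diamond over $E_\gp$, then $\Delta$ acts on $V_{\breve F}$ by the $k$-linear automorphisms
\begin{equation}\label{gamma}
\gamma_w=(\mathrm{id}_V\times\Spd(w^{-1}))\circ\phi^{n(w)},
\end{equation}
where $\phi$ is the absolute $q$-Frobenius. The quotient $\Div=\Spd\breve F/\Delta$ is the diamond $\Div^1$ of \cite{FS} for the field $E_\gp$.

Let $\Bun$ be the stack of $G_{\Q_p}$-bundles on the Fargues--Fontaine curve. Let $\cF$ be the flag variety $\mathrm{Gr}_{G,\mu^{-1}}$ over $\breve F$, which parametrizes modifications of the trivial bundle. The group $G(\Q_p)$ acts on it from the right and $\Delta$ acts by \eqref{gamma}. Both actions preserve the map $\cF\to\Bun$ which records the modified bundle. Let
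$$\Bun\stackrel{h_1}{\longleftarrow}\mathrm{Hck}\stackrel{h_2}{\longrightarrow}\Bun\times\Div$$
be the Hecke stack of all modifications of this type. The map $h_2$ is a bundle of flag varieties, and the fiber of $h_1$ over the trivial bundle is $\cF/\Delta$. Put $T=h_{2\sharp}h_1^*$ and $\cC=D(\Bun)$.

\begin{thm}[Scholze]\label{scholze}
\begin{itemize}
\item[(i)] $\Spd\breve F$ is cohomologically smooth over $k$. Smooth representations of $G(\Q_p)$ embed into $\cC$, by extension by zero from the open substack of trivial bundles.
\item[(ii)] $\cC\otimes_{D(k)}D(\Div)$ is a full subcategory of $D(\Bun\times\Div)$, and $T$ takes values in it.
\item[(iii)] $D(\Div)$ consists of Weil--Deligne representations with coefficients in $D(k)$. The forgetful functor is pull-back to $S$ followed by $\Psi$. Thus $W$ acts on the induced functor $\omega:\cC\otimes_{D(k)}D(\Div)\to\cC$.
\item[(iv)] Perfect complexes on the stack of $L$-parameters act on $\cC$. Functions on this stack act on smooth representations through the Bernstein center, as above. Up to a shift and a Tate twist from $D(k)$, the functor $\omega T$ with its $W$-action is the action of the vector bundle $\varphi\mapsto r_\varphi$.
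\end{itemize}
\end{thm}
\begin{proof}
See \cite{S2}: sections 2 and 3 for (i), section 4 for (iii), and sections 3, 5 and 6 for (ii) and (iv). The factor $q^{n(w)d/2}$ appears because $T$ is the normalized Hecke operator of a minuscule Schubert variety, twisted by $(d/2)$ and shifted by $d$; compare \cite[section 9]{DHKZ1}.
\end{proof}

The action in (iii) comes from the presentation $\Div=[S/W]$. In particular, let $B\in\cC$ carry an action of $\Delta$, and let $\tilde B$ be obtained from it by descent along $\Spd\breve F\to\Div$. Then $\omega\tilde B$ is $B$ with its given action.

\begin{rem}
The conventions in the literature differ by interchanging $\mu$ and $\mu^{-1}$, uniformly in the group. That ours give the weight $\mu$ in (iv) can be read off from tori. There theorem \ref{main} says that $w$ acts as the translation by $N_{E_\gp/\Q_p}\mu(\mathrm{art}^{-1}w)$, which is the reciprocity law of the canonical model.
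\end{rem}

Put $\cF_K=[\cF/K_p]$ and $\cF'=[\cF/K_p']\times_{\Spd\breve F}S$, and let $\cB=\Bun\times S$. By (i), both $\cF'$ and $\cF_K\times S$ are cohomologically smooth over $\cB$. Right translation by $g_\nu$, followed by $\gamma_{w_\nu}$, defines $\cB$-maps
$$s_\nu:\cF'\longrightarrow\cF_K\times S.$$

\begin{prop}\label{CH}
The morphism $\sum_\nu c_\nu\mot{s_\nu}:\mot{\cF'/\cB}\to\mot{\cF_K\times S/\cB}$ is negligible.
\end{prop}
\begin{proof}
The representation $\Lambda[G(\Q_p)/K_p]$ is the motive of the \'etale map $[*/K_p]\to\Bun$. By base change its image under $T$ is
$$Q=\mot{[\cF_K/\Delta]\,/\,\Bun\times\Div}.$$
Define $Q'$ in the same way for $K_p'$. Its pull-back to $\cB$ is $\mot{\cF'/\cB}$. Let $\rho_\nu:Q'\to Q$ be induced by the map of $G(\Q_p)$-sets $xK_p'\mapsto xg_\nu K_p$. Geometrically it is right translation by $g_\nu$.

Apply the Cayley--Hamilton theorem to the endomorphism $a$ of the vector bundle in (iv). It gives $\sum_ia^i\circ\omega T(A_i)=0$ on $\omega Q$. Composing with $\omega(\rho_0)$ and using \eqref{expand}, we find
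\begin{equation}\label{zero}
\sum_\nu c_\nu\,w_\nu\circ\omega(\rho_\nu)=0.
\end{equation}
The object $B=\mot{\cF_K/\Bun}$ of $\cC$ has an action of $\Delta$, and $\tilde B$ is the motive of $[(\cF_K\times\Spd\breve F)/\Delta]$ over $\Bun\times\Div$. The graph of $\cF_K\to\Spd\breve F$ therefore induces a morphism $e:Q\to\tilde B$. By (ii) it lies in $\cC\otimes_{D(k)}D(\Div)$, so $\omega(e):\omega Q\to B$ is $W$-equivariant.

Over $\cB$ we have $\mot{s_\nu}=\mot{\gamma_{w_\nu}}\circ e\circ\rho_\nu$, and this composite comes from $\cC\otimes_{D(k)}D(S)$. The functor $1\otimes\Psi$ sends $\sum c_\nu\mot{s_\nu}$ to the composite of $\omega(e)$ with the left side of \eqref{zero}. Now use lemma \ref{negl}.
\end{proof}

\section{A Proposition on Isogenous Points}\label{global}

\subsection{Integral models}
Let $M^\circ$ be the locus of potentially good reduction of Imai and Mieda \cite{IM}. It is a quasi-compact open subspace of the adic space attached to $M_{E_\gp}$.

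\begin{defn}\label{model}
An integral model of $M$ is a flat quasi-projective $\cO_F$-scheme $\cM$ with generic fiber $M_F$, where $F/E_\gp$ is finite Galois, such that the semilinear action of $\Gal(F/E_\gp)$ extends to $\cM$. It is complete if the adic generic fiber of its $p$-adic completion is $M^\circ_F$.
\end{defn}

For $F=E_\gp$ the condition on the Galois action is empty. Complete models exist: after blowing up a projective model of a compactification, $M^\circ$ is the tube of an open subset of the special fiber, and one removes its complement and the horizontal boundary. In the Hodge type case, every model which is proper over a Siegel moduli scheme is complete.

Fix a model, and an equivariant open immersion with dense image $\cM\subset\cP$ into a flat projective $\cO_F$-scheme. One obtains $\cP$ as the closure of $\cM$ in the product of the conjugates of any projective compactification. We extend scalars to $\cO=\cO_{\breve F}$ without changing the notation. Let $\Mbar\subset P$ be the special fibers, and put $\partial P=P-\Mbar$.

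For $w\in W^+$ let $\Gamma_w$ be the $n(w)$-th power of the absolute $q$-Frobenius of $P$, followed by the automorphism induced by $\mathrm{id}_M\times\Spec(w^{-1})$. It is a finite $k$-endomorphism of $P$ with $\Gamma_w^{-1}(\Mbar)=\Mbar$, and it takes the reduction of $x\in M(C)$ to that of $w(x)$. If $F=E_\gp$, it is a power of the usual Frobenius endomorphism. Comparing with \eqref{gamma} gives
\begin{equation}\label{equiv}
\spe\circ\gamma_w=\Gamma_w\circ\spe\quad\text{on}\quad M^\diamond\times S.
\end{equation}

An element $A=\sum_jn_jg_jK_p$ of the Hecke algebra defines the finite correspondence $\iota(A):x\mapsto\sum_jn_j[xg_j]$ on $M$. Let $\ibar(A)$ be its specialization, the cycle of the special fiber of its closure in $\cM\times_\cO\cM$. Let $w\in W^+$ act on the cycles of $\Mbar\times\Mbar$ by $w_*=(\mathrm{id}\times\Gamma_w)_*$, and extend this linearly. Our object of study is the $d$-cycle
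$$Z_a=\ibar(H_a)(\Gamma_a):=\sum_i(a^i)_*\,\ibar(A_i).$$
If $\Mbar$ is smooth, $w_*$ is the product with the graph of $\Gamma_w$. So for a Frobenius element and hyperspecial $K_p$ this is the cycle in conjecture \ref{CR}.

\subsection{Igusa stacks}
Let $M_\infty$ be the inverse limit of the diamonds of the Shimura varieties of all levels, over $\breve F$, and let $M_\infty^\circ$ be the inverse image of $M^\circ$.

\begin{defn}
We say that $(G,X)$ has $(IS)$ at $\gp$ if there is a v-stack $\Igs$ over $\Bun$, with an action of $G(\Af^{\infty,p})$, and for each $F$ an isomorphism
$$M_\infty\cong\Igs\times_{\Bun}\cF$$
with the following properties. The group $G(\Af^{\infty,p})$ acts through the first factor, $G(\Q_p)$ and the $\gamma_w$ act through the second, and $M_\infty^\circ$ is the inverse image of an open substack $\Igs^\circ$.
\end{defn}

\begin{thm}[{\cite[theorem I]{DHKZ2}}]\label{igusa}
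Every Shimura datum of abelian type has $(IS)$ at every prime.
\end{thm}

This was conjectured by Scholze, and builds on \cite{Zh,DHKZ1,Kim}. The references state the formula over $E_\gp$. That the absolute Frobenius acts through the second factor is one of Kim's axioms \cite[definition 5.4]{Kim}, and it gives the assertion on the $\gamma_w$ after base change.

Assume $(IS)$ from now on, and put $\cI=[\Igs/K^p]$. Then
\begin{equation}\label{product}
[M_\infty/K]\cong\cI\times_{\Bun}\cF_K.
\end{equation}
As $K$ is neat, the left side is a gerbe over $M^\diamond$, banded by the closure in $K$ of its rational central elements. In the Hodge type case this group is trivial.

Let $L$ be an algebraically closed perfectoid field over $k$, with residue field $k'$. A point $x\in M^\diamond(L,\cO_L)$ has a reduction $\bar x\in P(k')$. We call two such points $x,y$ \emph{isogenous} if they have lifts to $M_\infty$ with isomorphic images in $\Igs$. Their untilts may differ. An \emph{isogeny locus} is the Zariski closure in $\Mbar\times P$ of a point $(\bar x,\bar y)$, where $x,y$ are isogenous and $\bar x\in\Mbar(k')$.

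\begin{lem}\label{proper}
If $\cM$ is proper or complete, every isogeny locus lies in $\Mbar\times\Mbar$ and is proper over both factors.
\end{lem}
\begin{proof}
The proper case is trivial, so let $\cM$ be complete. Let $x,y$ be isogenous, with lifts $(\xi,f)$ and $(\xi,f')$, and let $(x_0,y_0)$ lie in the closure of $(\bar x,\bar y)$ in $P\times P$. By symmetry it suffices to show that $x_0\in\Mbar$ implies $y_0\in\Mbar$.

Choose a valuation ring of $k'$ over $k$ with center $(x_0,y_0)$, and let $L^+\subset\cO_L$ be its inverse image. By completeness, $x_0\in\Mbar$ means that $x$ extends to a $\Spa(L,L^+)$-point of $M^\circ$. Then its lift extends too, so $\xi$ extends to a point of $\Igs^\circ$. The points of $\cF$ and of $\Bun$ with values in $\Spa(L,L^+)$ do not depend on $L^+$. Hence $(\xi,f')$ extends to a point of $M_\infty^\circ$, which means that $y_0\in\Mbar$.
\end{proof}

\begin{prop}\label{support}
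There is a finite union $\Sigma_0$ of isogeny loci which contains the support of $Z_a$, and such that $Z_a=0$ in $CH_d(\Sigma_0\cap(\Mbar\times\Mbar))$.
\end{prop}
\begin{proof}
Let $\Phi$ be the directed set of those closed subsets of $P\times P$ which are the union of $\partial P\times P$ and of finitely many isogeny loci.

\emph{Step 1: passage to a regular scheme.} Let $M'$ be the Shimura variety of level $K'=K^pK_p'$ over $\breve F$. Right translation gives finite \'etale maps $g_\nu:M'\to M$ for $0\leq\nu\leq N$. Let $\cY_0$ be the normalization in $M'$ of the closure of its image in $\cP^{N+1}$. It is flat and projective over $\cO$, and has maps $g_\nu:\cY_0\to\cP$. By finiteness, $g_0^{-1}(M)=M'$. For a flat projective $\cY$ of relative dimension $d$ mapping to $\cY_0$ put
$$\bar t_\nu=(g_0,\Gamma_{w_\nu}g_\nu):\Ybar\to P\times P,\qquad\zeta(\cY)=\sum_\nu c_\nu\,\bar t_{\nu*}[\Ybar].$$
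Specialization of cycles commutes with proper push-forward \cite[section 20.3]{Fu}. So by \eqref{expand} the restriction of $\zeta(\cY_0)$ to $\Mbar\times\Mbar$ is $\deg(M'/M)\,Z_a$. By \cite{dJ}, each component of $\cY_0$ has a connected regular projective alteration $\cY$, and $\zeta(\cY_0)$ is a rational linear combination of the cycles $\zeta(\cY)$. It is therefore enough to prove the following for such a $\cY$:
\begin{itemize}
\item[$(*)$] For some $\Sigma\in\Phi$ containing all $\bar t_\nu(\Ybar)$, the class of $\zeta(\cY)$ in $CH_d(\Sigma)$ comes from $CH_d(\partial P\times P)$.
\end{itemize}

\emph{Step 2: a relative zero cycle.} Write $\hat Y=Y_C^{an}$. Let $j:U\to\hat Y$ be the inverse image of $(\partial P)^\dagger$ under $\spe\circ g_0$. It is open by lemma \ref{tube}. Let $i:Y^\circ\to\hat Y$ be its closed complement, which maps to $M'^{an}_C$. Consider the open subsheaves
$$\cU=\bigcup_{\Sigma\in\Phi}\Sigma^\dagger\subset P^\dagger\times_SP^\dagger,\qquad
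\cV=\hat Y\times_{P^\dagger}\cU\subset\hat Y\times_SP^\dagger,$$
where the fiber product uses $\spe\circ g_0$ and the first projection. By lemmas \ref{good} and \ref{tube}, $\cV$ is good over $\hat Y$, and
\begin{equation}\label{colim}
\HH_d(\cU)=\varinjlim_{\Sigma\in\Phi}CH_d(\Sigma).
\end{equation}
The restriction of $\cV$ to $U$ is $U\times_SP^\dagger$.

If $y$ is a geometric point of $Y^\circ$, then $g_0(y)$ and $\gamma_{w_\nu}g_\nu(y)$ are isogenous by $(IS)$. Every generic point of $\Ybar$ is the reduction of a geometric point of $\hat Y$. In view of \eqref{equiv}, each $\bar t_\nu(\Ybar)$ thus lies in a member of $\Phi$. So the maps $\bar t_\nu\circ\spe$ define sections $t_\nu:\hat Y\to\cV$. Put
$$\tau=\sum_\nu c_\nu\mot{t_\nu}:\Lambda\longrightarrow\mot{\cV/\hat Y}.$$

\emph{Step 3: $i^*\tau$ is negligible.} By lemma \ref{good}(iii) we may check this on the gerbe $\tilde Y=Y^\circ\times_{M'^\diamond}[M_\infty/K']$. It maps to $\cI$ and to $\cF'$, compatibly over $\Bun$. Put
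$$\cN=\tilde Y\times_{\Bun}\cF_K=\tilde Y\times_\cB(\cF_K\times S).$$
The composites of $\tilde Y\to\cF'$ with the $s_\nu$ give sections $s'_\nu:\tilde Y\to\cN$. Pull back proposition \ref{CH} to $\tilde Y$, and compose with the tautological section of $\tilde Y\times_\cB\cF'$. This shows that
$$\sum_\nu c_\nu\mot{s_\nu'}:\Lambda\longrightarrow\mot{\cN/\tilde Y}$$
is negligible.

From \eqref{product} we get a map $u:\cN\to\cI\times_{\Bun}\cF_K\to M^\diamond$, and $(IS)$ shows that $u\circ s'_\nu=\gamma_{w_\nu}\circ g_\nu$. Consider
$$(\mathrm{pr},\spe\circ u):\cN\longrightarrow\tilde Y\times_SP^\dagger.$$
For every geometric point $(y,f)$ of $\cN$, the points $g_0(y)$ and $u(y,f)$ are isogenous. Since $\cV$ is an open subsheaf, the map factors through $\tilde Y\times_{\hat Y}\cV$. By \eqref{equiv} it carries $s_\nu'$ to $t_\nu$. This proves the claim.

\emph{Step 4: integration over $\hat Y$.} By step 3 and the triangle in (M1), the composite of $\tau$ with the map to $\mot{\cV/\hat Y}\otimes\cL$ factors through
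$$j_!j^*\big(\mot{\cV/\hat Y}\otimes\cL\big)=\mot{U\times_SP^\dagger/\hat Y}\otimes\cL.$$
The structure map $f:\hat Y\to S$ is smooth. Apply $f_\sharp$, then $\Psi$, and then the left inverse $\Psi\cL\to\Lambda$ of the unit. We conclude that
$$\sum_\nu c_\nu\,t_{\nu*}:\HH_d(\hat Y)\longrightarrow\HH_d(\cV)$$
factors through $\HH_d(U\times_SP^\dagger)$.

By proposition \ref{fund} there is a class in $\HH_d(\hat Y)$ whose image in $\HH_d(\Ybar^\dagger)=CH_d(\Ybar)$ is $[\Ybar]$. Evaluate on this class and project to $\cU$. Under \eqref{colim} the result is the class of $\zeta(\cY)$. As $U\times_SP^\dagger\to\cU$ factors through $(\partial P\times P)^\dagger$, this class comes from $CH_d(\partial P\times P)$. The resulting equation in the direct limit holds for some $\Sigma\in\Phi$, which is $(*)$.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{main}
Let $(G,X)$ be a Shimura datum which has $(IS)$ at $\gp$, for example any datum of abelian type. Let $K=K^pK_p$ be neat, let $\cM$ be an integral model and let $a\in\Lambda[W^+]$.
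\begin{itemize}
\item[(i)] $\ibar(H_a)(\Gamma_a)=0$ in $CH_d(\Mbar\times\Mbar)$.
\item[(ii)] If $\cM$ is proper or complete, then every $\ibar(A)$ has support proper over both factors, and $\ibar(H_a)(\Gamma_a)=0$ in $\Lambda\otimes C_{rat}(\Mbar,\Mbar)$.
\item[(iii)] If all isogeny loci have dimension at most $d$, then $\ibar(H_a)(\Gamma_a)$ is the zero cycle.
\end{itemize}
\end{thm}
\begin{proof}
Part (i) follows from proposition \ref{support} by push-forward. The generic point of a component of $\ibar(A)$ is the reduction of a pair of points related by a Hecke correspondence at $p$, and such points are isogenous. So (ii) follows from lemma \ref{proper} and the same proposition. For (iii), note that there are no non-trivial rational equivalences between $d$-cycles on a scheme of dimension at most $d$.
\end{proof}

\begin{rem}
If $\cM$ is smooth and complete, then $C_{rat}(\Mbar,\Mbar)$ is a ring and $\ibar$ is multiplicative, by \cite[lemma B.1]{Bu}. So (ii) is a polynomial equation in that ring. If $\cM$ is smooth and projective, it is an equation between endomorphisms of the Chow motive of $\Mbar$.
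\end{rem}

\section{Examples of models with and without an identity of cycles}\label{examples}

\subsection{Models over very special level}
Let $(G,X)$ be of Hodge type and let $\cG$ be a parahoric model of $G_{\Q_p}$. Let $\cS$ be the canonical integral model of level $K^p\cG(\Z_p)$ in the sense of Pappas and Rapoport \cite{PR,DHKZ1}. It is complete. Recall that $\cG$ is called very special if it is special over $\breve\Q_p$. Every quasi-split group has such a model, and hyperspecial models are very special.

\begin{thm}\label{exact}
Let $G_{\Q_p}$ be quasi-split, let $\cG$ be very special and let $K_p$ be any open subgroup of $\cG(\Z_p)$. Let $\cM$ be an integral model which is finite over $\cS$, for instance the normalization of $\cS$ in $M_F$. Then $Z_a=0$ as a cycle, for all $a\in\Lambda[W^+]$.
\end{thm}

We have to bound the dimension of the isogeny loci. The count is the one suggested by the product structure of Newton strata of Oort and Mantovan, in the form of \cite{CS}. For hyperspecial level compare \cite{Lee}. We give an argument which is valid for all $p$.

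Write $\cS^\diamond$ for the v-sheaf of the $p$-adic completion of $\cS$ over $\cO$, and $\Sht$ for the stack of $\cG$-shtukas of type $\mu$ over $\cO$. By \cite[theorem VII]{DHKZ1}, formula \eqref{product} over the locus of good reduction extends to
$$\cS^\diamond\cong\cI^\circ\times_{\Bun}\Sht,\qquad\cI^\circ=[\Igs^\circ/K^p].$$
An element $b\in G(\breve\Q_p)$ gives a bundle $\cE_b:\Spd k\to\Bun$. Let $\Ig$ and $\cR$ be the fibers of $\cI^\circ$ and $\Sht$ over it. Then $\Ig\times\cR$ classifies points of $\cS^\diamond$ together with an isomorphism of their bundle with $\cE_b$. Let $\pi:\Ig\times\cR\to\cS^\diamond$ be the projection. We need the following local facts, in which $k'\supset k$ is algebraically closed and $L$ is an algebraically closed perfectoid field over $k$.
\begin{itemize}
\item[(L1)] The generic fiber of $\cR$ is a smooth rigid space of dimension $d$. The points of $\cR$ over $\Spd k'$ are the $k'$-points of the affine Deligne--Lusztig variety $X_b=X_\cG(b,\mu^{-1})$, and those of $\cS^\diamond$ are the $k'$-points of $\cS$. See \cite[lectures 18, 24, 25]{SW} and \cite[section 3]{PR}.
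\item[(L2)] Bundles over $\Spd k'$ are $G$-isocrystals over $k'$ \cite{An}. Isomorphisms between them are unaffected by enlarging $k'$ \cite{RR}.
\item[(L3)] Consider a shtuka over $\Spd\cO_{L^\sharp}$, for an untilt $L^\sharp$. An isomorphism of its bundle with $\cE_b$ over $\Spd L$ extends to $\Spd\cO_L$. Indeed, the shtuka comes from a Breuil--Kisin--Fargues module \cite{Gu}, and restriction of $\varphi$-modules from $\cY_{[r,\infty]}$ to $\cY_{[r,\infty)}$ is fully faithful \cite[theorem 13.2.1]{SW}.
\item[(L4)] $\Aut(\cE_b)$ is an extension of a locally profinite group by an iterated extension of the spaces of sections of vector bundles of positive slopes. Their degrees add up to $d_b=\langle2\rho,\nu_b\rangle$. See \cite[proposition III.5.1]{FS}.
\item[(L5)] If $G_{\Q_p}$ is quasi-split, $\cG$ is very special and $X_b$ is not empty, then $2\dim X_b=d-d_b-\mathrm{def}(b)\leq d-d_b$. See \cite[theorem 2.29]{He} and \cite{Ha}.
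\end{itemize}

\begin{lem}\label{dim}
Let $x,y$ be isogenous $L$-points of the generic fiber of $\cS^\diamond$, whose bundle is isomorphic to $\cE_b$. Then
$$\trdeg_kk(\bar x,\bar y)\leq d_b+2\dim X_b.$$
\end{lem}
\begin{proof}
Write $x=\pi(\xi,v)$ and $y=\pi(\xi,v')$. Both $x$ and $y$ extend to $\Spd\cO_L$, and by (L3) so do $\xi$, $v$ and $v'$. As $\cS$ is separated, the extensions of $x$ and $y$ are unique. Restricting to the residue field $k'$ of $L$ we get
$$\bar x=\pi(\bar\xi,\bar v),\qquad\bar y=\pi(\bar\xi,\bar v'),\qquad\bar v,\bar v'\in X_b(k').$$
Choose $v_0\in X_b(k)$, put $z=\pi(\bar\xi,v_0)\in\cS(k')$, and let $k''$ be the algebraic closure of $k(z)$ in $k'$. By (L2) the point $\bar\xi$ is defined over $k''$. So it remains to show that $\trdeg_kk''\leq d_b$.

For a valued field $L'$ let $\delta(L')$ be the transcendence degree over $k$ of its residue field. The generic fiber of $\cR$ contains $v$, so it is not empty. By (L1) it has a point $v_1$ whose completed residue field has $\delta=d$, for instance a point of the Shilov boundary of an affinoid open subset. Regard $\bar\xi$ and $v_1$ as points over an algebraically closed perfectoid field $L'$. We choose $L'$ so that, in its residue field, $k''$ is algebraically independent of the residue field belonging to $v_1$.

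The point $\pi(\bar\xi,v_1)$ lies on a rigid space of dimension $d$. Hence it is defined over a complete algebraically closed subfield $L_1\subset L'$ with $\delta(L_1)\leq d$. Its bundle is isomorphic to $\cE_b$ already over $L_1$. So $(\bar\xi,v_1)$ is the translate of an $L_1$-point by some $\alpha\in\Aut(\cE_b)(L')$.

A vector bundle of positive slopes contains a trivial bundle of the same rank, with a torsion quotient whose length is the degree. Therefore, by (L4), $\Aut(\cE_b)$ has over $L_1$ a finite filtration whose quotients are locally profinite groups and exactly $d_b$ affine lines over untilts of $L_1$. The quotient maps are surjective on points with values in complete algebraically closed fields. Going down the filtration, we see that $\alpha$ becomes defined after $d_b$ steps, each of which adjoins one element to an untilt and passes to the completed algebraic closure. Each step raises $\delta$ by at most one.

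Thus $(\bar\xi,v_1)$ is defined over a subfield $L_2\subset L'$ with $\delta(L_2)\leq d+d_b$. In particular both $v_1$ and $z=\pi(\bar\xi,v_0)$ are defined over $L_2$. By the choice of $L'$ this gives $d+\trdeg_kk''\leq\delta(L_2)\leq d+d_b$.
\end{proof}

\begin{proof}[Proof of theorem \ref{exact}]
Being finite over $\cS$, the model $\cM$ is complete. Isogenous points of $M$ have isogenous images at parahoric level, and a finite map does not change the transcendence degree of $(\bar x,\bar y)$. By lemma \ref{dim} and (L5), all isogeny loci have dimension at most $d$. Now apply theorem \ref{main}(iii).
\end{proof}

Theorems \ref{igusa}, \ref{main} and \ref{exact} together prove theorem \ref{intro}.

\subsection{Models on which the cycle is not zero}\label{counter}
Let $d>0$ and $a=w$ with $n(w)>0$. Let $g_\nu:M'\to M$ be the coverings in step 1 of the proof of proposition \ref{support}. If $\cM$ is normal, each component of $\Mbar$ defines a valuation of the function field of a component of $M$.

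\begin{prop}\label{nonzero}
Let $\cM$ be normal. Suppose that there is a non-empty $\Gamma_w$-stable set $\mathfrak D$ of components of $\Mbar$ whose valuations split completely in all the coverings $g_0,\dots,g_N$. Then the cycle $Z_w$ is not zero.
\end{prop}
\begin{proof}
We look only at those components of cycles which dominate a member of $\mathfrak D$ in each factor. This condition is unaffected by $\mathrm{id}\times\Gamma_w$. Such a component of $\ibar(A_i)$ is dominated by a component of the special fiber of $\cY_0$. By the splitting hypothesis it is therefore birational to both of its projections. Its image under $\mathrm{id}\times\Gamma_w^i$ has degree $1$ over the first projection and degree $q^{in(w)d}$ over the second. Hence terms of $Z_w$ with different $i$ cannot cancel. As $A_m=1$, the graph of $\Gamma_w^m$ on each member of $\mathfrak D$ occurs with positive multiplicity.
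\end{proof}

For a first example let $G$ be the multiplicative group of an indefinite quaternion algebra over $\Q$ which is ramified at $p$, and let $K_p$ be the maximal compact subgroup. It is normal in $G(\Q_p)$, so the $g_\nu$ are automorphisms of $M$. Thus $Z_w\neq0$ on every normal model with non-empty special fiber. In particular, theorem \ref{exact} has no analogue for this group, which is not quasi-split at $p$.

For a second example let $(G,X)$ be any datum of abelian type with $d>0$, and let $\gp$ and $K_p$ be arbitrary. Choose $F$ so that some point of $M^\circ$ and all its preimages under the $g_\nu$ are $F$-rational. The coverings split over a small closed polydisc around this point, and over its Galois conjugates. After an equivariant blow-up in the special fiber of a complete model, followed by normalization, the Gauss points of these polydiscs correspond to components of $\Mbar$. By proposition \ref{nonzero}, $Z_w\neq0$ on the resulting complete model. So the rational equivalence in theorem \ref{main}(ii) is needed at every prime and level.

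\appendix
\section{Specialization of the fundamental class}

Let $\cO$ be the ring of integers of a finite extension of $\breve\Q_p$ in $C$. We write $[\Ybar]$ for the cycle of the special fiber of a flat $\cO$-scheme $\cY$, with its multiplicities.

\begin{prop}\label{fund}
Let $\cY$ be a connected regular $\cO$-scheme which is flat and projective of relative dimension $d$. Then $[\Ybar]$ lies in the image of
$$\spe_*:\HH_d(Y_C^{an})\longrightarrow\HH_d(\Ybar^\dagger)=CH_d(\Ybar).$$
\end{prop}
\begin{proof}
On smooth $C$-varieties, the functor $Y\mapsto\mot{Y^{an}/S}$ is symmetric monoidal and $\Af^1$-invariant, satisfies \'etale hyperdescent, and makes the Tate object invertible. It therefore extends to the category of \'etale motives over $C$, which with our coefficients is $DM(C,\Lambda)$ \cite{CD}. For smooth projective $Y/C$ this gives maps
$$\mathrm{cl}:CH_d(Y)=\Hom(\Lambda(d)[2d],\gh(Y))\longrightarrow\HH_d(Y^{an}),$$
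compatible with push-forward. The class $[\PP^d_C]$ is a split monomorphism of motives, so $\mathrm{cl}[\PP^d_C]\neq0$. By lemma \ref{tube}(ii) we get $\spe_*\mathrm{cl}[\PP^d_C]=c\,[\PP^d_k]$ with $c\neq0$. We show that the cycle
$$\eta=\spe_*\mathrm{cl}[Y_C]-c\,[\Ybar]\in CH_d(\Ybar)$$
is zero. It is a linear combination of the components of $\Ybar$.

Let $L$ be very ample on $\cY$, and embed $\cY$ into $\PP^n_\cO$ accordingly. The classes of $[Y_C]$ and of $[\Ybar]$ in projective space are the same multiple of the class of a linear subspace. By functoriality of $\spe$ and $\mathrm{cl}$, the image of $\eta$ in $CH_d(\PP^n_k)$ vanishes. In other words $(L^d\cdot\eta)=0$. This finishes the proof if $d=0$, because $\Ybar$ is connected.

Let $d>0$. The polynomial function $L\mapsto(L^d\cdot\eta)$ on $\mathrm{Pic}(\cY)$ vanishes on ample classes, hence identically, and so does its polarization. As $\cY$ is regular, $\eta$ is itself a combination of Cartier divisors. Write $[\Ybar]=\sum_iD_i$, where the $D_i$ are the components with their multiplicities, and $\eta=\sum_i\lambda_iD_i$. The divisor $[\Ybar]$ is principal, so for ample $L$ we obtain, as in Zariski's lemma,
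$$0=(L^{d-1}\cdot\eta\cdot\eta)=-\sum_{i<j}(\lambda_i-\lambda_j)^2\,(L^{d-1}\cdot D_i\cdot D_j).$$
The intersection numbers on the right are positive if $D_i$ meets $D_j$, and zero otherwise. Since $\Ybar$ is connected, all $\lambda_i$ are equal. Now $(L^d\cdot\eta)=0$ gives $\eta=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} J. Ansch\"utz, {\em $G$-bundles on the absolute Fargues--Fontaine curve}, Acta Arith. 207 (2023)

\bibitem{BGV} F. Binda, M. Gallauer, A. Vezzani, {\em Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099

\bibitem{BR} D. Blasius, J.D. Rogawski, {\em Zeta functions of Shimura varieties}, Proc. Symp. Pure Math. 55 (1994), part 2

\bibitem{Bu} O. B\"ultel, {\em The congruence relation in the non-PEL case}, arXiv:1403.3962

\bibitem{BW} O. B\"ultel, T. Wedhorn, {\em Congruence relations for Shimura varieties associated to some unitary groups}, J. Inst. Math. Jussieu 5 (2006)

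\bibitem{CHZ} A. Caraiani, L. Hamann, M. Zhang, {\em Intersection cohomology of Igusa stacks}, arXiv:2607.25889

\bibitem{CS} A. Caraiani, P. Scholze, {\em On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017)

\bibitem{CD} D.-C. Cisinski, F. D\'eglise, {\em Triangulated categories of mixed motives}, Springer 2019

\bibitem{DHKZ1} P. Daniels, P. van Hoften, D. Kim, M. Zhang, {\em Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348

\bibitem{DHKZ2} P. Daniels, P. van Hoften, D. Kim, M. Zhang, {\em Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921

\bibitem{FC} G. Faltings, C.-L. Chai, {\em Degeneration of abelian varieties}, Springer 1990

\bibitem{FS} L. Fargues, P. Scholze, {\em Geometrization of the local Langlands correspondence}, arXiv:2102.13459

\bibitem{Fu} W. Fulton, {\em Intersection theory}, second edition, Springer 1998

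\bibitem{Gl} I. Gleason, {\em Specialization maps for Scholze's category of diamonds}, arXiv:2012.05483

\bibitem{Gu} A. G\"uthge, {\em Perfect-prismatic $F$-crystals and $p$-adic shtukas in families}, preprint 2023

\bibitem{Ha} P. Hamacher, {\em On the geometry of affine Deligne--Lusztig varieties for quasi-split groups with very special level}, arXiv:2012.09880

\bibitem{He} X. He, {\em Hecke algebras and $p$-adic groups}, Current Developments in Mathematics 2015

\bibitem{vdH} T. van den Hove, {\em The stack of spherical Langlands parameters}, preprint 2024

\bibitem{IM} N. Imai, Y. Mieda, {\em Potentially good reduction loci of Shimura varieties}, Tunisian J. Math. 2 (2020)

\bibitem{dJ} A.J. de Jong, {\em Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996)

\bibitem{Ke} S. Kelly, {\em Voevodsky motives and $l$dh-descent}, Ast\'erisque 391 (2017)

\bibitem{Kim} D. Kim, {\em On the uniqueness and functoriality of Igusa stacks}, preprint 2025

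\bibitem{Ko} T. Koshikawa, {\em Eichler--Shimura relations for local Shimura varieties}, arXiv:2106.10603

\bibitem{Kos} J.-S. Koskivirta, {\em Congruence relations for Shimura varieties associated to unitary groups}, arXiv:1211.1758

\bibitem{La} V. Lafforgue, {\em Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018)

\bibitem{Lee} S.Y. Lee, {\em Eichler--Shimura relations for Shimura varieties of Hodge type}, arXiv:2006.11745

\bibitem{Li} H. Li, {\em Congruence relations of GSpin Shimura varieties}, arXiv:1812.11261

\bibitem{Mo} B. Moonen, {\em Serre--Tate theory for moduli spaces of PEL type}, Ann. Sci. \'Ec. Norm. Sup. 37 (2004)

\bibitem{PR} G. Pappas, M. Rapoport, {\em $p$-adic shtukas and Shimura varieties}, Camb. J. Math. 12 (2024)

\bibitem{RR} M. Rapoport, M. Richartz, {\em On the classification and specialization of $F$-isocrystals with additional structure}, Compositio Math. 103 (1996)

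\bibitem{S1} P. Scholze, {\em Berkovich motives}, arXiv:2412.03382

\bibitem{S2} P. Scholze, {\em Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944

\bibitem{SW} P. Scholze, J. Weinstein, {\em Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207 (2020)

\bibitem{We} T. Wedhorn, {\em Congruence relations on some Shimura varieties}, J. reine angew. Math. 524 (2000)

\bibitem{Wu} Z. Wu, {\em $S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas}, arXiv:2110.10350

\bibitem{XZ} L. Xiao, X. Zhu, {\em On vector-valued twisted conjugate invariant functions on a group}, arXiv:1802.05299

\bibitem{Zh} M. Zhang, {\em A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, thesis, Bonn 2023

\end{thebibliography}
\end{document}
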